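\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\ord}[1]{^{\langle #1\rangle}}

\title{A weak Hilbert space need not contain\\ an unconditional basic sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a Banach space $X$ with a basis such that every $n$-dimensional subspace of $X$ has a subspace of codimension $O(\log n)$ which is $O(1)$-Euclidean and $O(1)$-complemented in $X$. Thus $X$ is a weak Hilbert space, and it satisfies the Johnson-Lindenstrauss lemma. We also show that $X$ is hereditarily indecomposable. This gives a negative answer to the question whether every weak Hilbert space contains an unconditional basic sequence.
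\end{abstract}

\section{Introduction}

A Banach space $X$ is a weak Hilbert space, in the sense of Pisier~\cite{P88,P89}, if there are $\delta,C>0$ such that every finite dimensional subspace $E\subseteq X$ has a subspace $G$ with
\begin{equation}\label{eq:weak}
\dim G\ge \delta\dim E\qquad\mathrm{and}\qquad c_2(G)\le C
\end{equation}
which is the range of a projection on $X$ of norm at most $C$. Here $c_2(G)$ is the Banach-Mazur distance from $G$ to Euclidean space, and scalars are real. Weak Hilbert spaces are superreflexive, have type $2-\e$ and cotype $2+\e$ for all $\e>0$, and have the uniform approximation property with linear growth~\cite{P89,JP91}. The basic non-Hilbertian example is the $2$-convexified Tsirelson space~\cite{FJ74,J80}. Johnson and Naor~\cite{JN10} showed that this example even satisfies the Johnson-Lindenstrauss lemma~\cite{JL84} (the J-L lemma below): any $n$ points can be mapped by a linear operator into a subspace of dimension $O(\log n)$ with their mutual distances distorted by $O(1)$. They also showed that the J-L lemma forces $c_2(E)\le 2^{2^{O(\log^*\dim E)}}$ for all finite dimensional subspaces $E$.

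One would like to know how much infinite dimensional structure these local conditions impose. A minimal requirement is the presence of an unconditional basic sequence. Gowers and Maurey~\cite{GM93} constructed a space without such a sequence. Their space is hereditarily indecomposable (HI), which means that for all infinite dimensional subspaces $Y,Z$ and all $\e>0$ there are $y\in Y$ and $z\in Z$ with $\|y-z\|<\e\|y+z\|$. By Gowers' dichotomy~\cite{Gow96}, asking whether every weak Hilbert space contains an unconditional basic sequence is the same as asking whether no weak Hilbert space is HI.

This question has been approached from both sides. Among HI spaces, Ferenczi~\cite{Fer97} found a uniformly convex one, and Deliyanni and Manoussakis~\cite{DM07} found an asymptotic $\ell_2$ one; the latter condition concerns successive blocks and not arbitrary subspaces. Among weak Hilbert spaces, Komorowski~\cite{Kom94} found one without an unconditional basis (see also~\cite{KT95}), and Su\'arez de la Fuente~\cite{Sua19} found a space without an unconditional basis that satisfies the J-L lemma. The closest result that we know of is due to Argyros, Beanland and Raikoftsalis~\cite{ABR10}. They used the Gowers-Maurey method to build a weak Hilbert space in which no block subspace is isomorphic to a proper subspace of itself. That space has an unconditional basis, and to our knowledge the question has remained open. We settle it by means of a space $X$ with a bimonotone basis $\{e_t\}_{t=1}^\infty$ and the following two properties.

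\begin{thm}\label{thm:euclid}
Let $m,n\in\N$ satisfy $m\ge 4\log_2 n+7$. Every $n$-dimensional subspace $G$ of the closed span of $\{e_t\}_{t\ge m}$ satisfies $c_2(G)\le 46$ and is the range of a projection on $X$ of norm at most $46$. Consequently $X$ is a weak Hilbert space and satisfies the J-L lemma.
\end{thm}

The usual way to prove such a statement~\cite{J80,NT92,ABR10} is to show that disjointly supported vectors far out along the basis behave like orthogonal ones. This is false in an HI space. We use instead the idea behind the upper bound of~\cite{JN10}: an $n$-dimensional space is close to Euclidean as soon as every set of $O(n^2)$ of its points admits a good linear map into Hilbert space, even if the map depends on the set. As in~\cite{JN10} and~\cite[Lemma 6.1]{FLM77}, the number $n^2$ comes from the dimension of the space of symmetric matrices. The advantage of a statement about $N$ points is that it can be proved by induction along the definition of a norm, by merging the $N$ expressions that compute the norms of the points. Our norm is designed so that such a merger loses only one constant factor, whatever the depth of the recursion. The resulting maps are bounded on all of $X$, so we can dispense with the Walsh averaging of~\cite{JN10} and apply the dimension count through Helly's theorem.

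\begin{thm}\label{thm:HI}
The space $X$ is hereditarily indecomposable. In particular, it contains no unconditional basic sequence.
\end{thm}

The proof of Theorem~\ref{thm:HI} follows the scheme of Schlumprecht~\cite{Sch91} and Gowers-Maurey~\cite{GM93}, with the coding of Maurey and Rosenthal~\cite{MR77}, in the mixed Tsirelson setting of Argyros and Deliyanni~\cite{AD97}. Other features of the construction also have precedents. Summing over several levels of a norm appears in~\cite{Ed91,OS95}, square sums of special functionals with disjoint sets of weights appear in~\cite{Gow94,AAT06}, and the removal of an initial window in Lemma~\ref{lem:merge} is in the spirit of~\cite{CJT84}.

\medskip

We turn to the definition of $X$. Let $c_{00}$ be the space of finitely supported sequences, which act on each other by the usual inner product. For a possibly infinite interval $I\subseteq\N$, the restriction of $x$ to $I$ is $Ix$. We write $y<z$ if $\max\supp y<\min\supp z$, and similarly for sets. A block sequence is a sequence of nonzero vectors $x_1<x_2<\cdots$.

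Let $\Sch_0$ consist of the subsets of $\N$ with at most one element, and let $\Sch_{n+1}$ consist of all unions $A_1\cup\cdots\cup A_d$ with $A_i\in\Sch_n$ and $A_i\subseteq[d,\infty)$. These are the Schreier families~\cite{AA92} in their modified form~\cite{ADKM98}. They increase with $n$ and are closed under taking subsets. Induction on $m$ gives
\begin{equation}\label{eq:compose}
A\in\Sch_m,\quad B_a\in\Sch_n\ \mathrm{and}\ B_a\subseteq[a,\infty)\ \mathrm{for}\ a\in A\quad\Longrightarrow\quad \bigcup_{a\in A}B_a\in\Sch_{m+n}.
\end{equation}
The case $n=0$ says that $\Sch_m$ is preserved when elements are moved to the right. The family of unions of $b$ members of $\Sch_n$ is denoted $\Sch_n^b$.

The repeated average~\cite{AMT98} of order $n$ along integers $t_1<t_2<\cdots$ is a probability vector $(\mu_1,\ldots,\mu_d)$. For $n=0$ it is $(1)$. For order $n+1$ one concatenates $t_1$ repeated averages of order $n$, each taken along the terms not yet used, and divides by $t_1$. By induction, $\{t_1,\ldots,t_d\}\in\Sch_n$, and $t_1,\ldots,t_l$ determine whether $l\le d$ and the value of $\mu_l$. Also $\mu_1=t_1^{-n}$ and $\mu_l\ge t_l^{-n}$, from which it follows inductively that $\mu_1\ge\cdots\ge\mu_d>0$.

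For integers $k\ge0$, which we call \emph{levels}, put
$$
\theta_k=2^{-2^{k+1}},\qquad n_0=2,\qquad n_{k+1}=2^{k+5}n_{k}.
$$
Thus $\theta_0=1/4$, $\theta_2=1/256$, $\theta_{k+1}=\theta_k^2$ and $\sum_{i\ge k}\theta_i\le2\theta_k$.

Fix an injection $\sigma$ which assigns an even number $\sigma(j;f_1,\ldots,f_d)>j$ to each odd $j$ and each finite, possibly empty, block sequence of rational vectors. For odd $j$, a \emph{node} is a rational block sequence $v=(f_1,\ldots,f_d)$, $d\ge1$, such that the repeated average $\mu$ of order $n_j$ along a sequence beginning with $\min\supp f_1,\ldots,\min\supp f_d$ has length at least $d$. We attach to it
$$
f_v=f_d,\qquad \mu_v=\mu_d,\qquad k_v=\sigma(j;f_1,\ldots,f_{d-1}),\qquad I_v=[\min\supp f_d,\max\supp f_d].
$$
The nodes form a tree under extension, with the empty sequence added as a root. Two nodes have the same level $k_v$ exactly when they have the same parent. A \emph{segment} is a nonempty set $s$ of consecutive nodes on a branch, and we set
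$$
g_s=\Big(\sum_{v\in s}\mu_v\Big)^{-1/2}\sum_{v\in s}\sqrt{\mu_v}\,f_v.
$$
A \emph{slot} is a pair $(k,I)$, where $k>j$ is even and $I$ is an interval. A \emph{unit} consists of a slot, a segment and another slot, any of which may be absent, whose intervals are successive in this order. Its \emph{atoms} are its slots and the nodes of its segment, so each atom $a$ has a level $k_a$ and an interval $I_a$. A \emph{$j$-configuration of size $b$} is a family of at most $b$ units in which no two atoms have the same level. Different units may overlap.

For a function $p:c_{00}\times\N\to[0,\infty)$ and a finite set $T\subseteq\N$ write
$$
p[T](x)=\sum_{\tau\in T}p(J_\tau x;\tau),
$$
where $J_\tau$ is the interval from $\tau$ up to, but not including, the next element of $T$; the last interval is infinite. We call the $J_\tau$ the $T$-intervals. Define functions $\f_k^{(\nu)}$ for $\nu\ge0$ as follows. Put $\f_k^{(0)}=0$ for $k\ge1$, and
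\begin{align}
\f_0^{(\nu)}(x;b)&=\theta_0\max_{|A|\le b}\sum_{t\in A}x_t^2,\qquad\qquad
\f^{(\nu)}(x;b)=\sup_{|F|\le b}\ \sum_{k\in F}\f_k^{(\nu)}(x;b),\label{eq:outer}\\
\f_k^{(\nu+1)}(x;b)&=\theta_k\sup\left\{\f^{(\nu)}[T](x):\ T\in\Sch_{n_k}^b\right\}\qquad(k\ge2\ \mathrm{even}),\label{eq:even}\\
\f_j^{(\nu+1)}(x;b)&=\theta_j\sup\Big\{\sum_{\mathrm{segments}\ s}g_s(x)^2+\sum_{\mathrm{slots}\ (k,I)}\f_k^{(\nu)}(Ix;b)\Big\}\qquad(j\ \mathrm{odd}).\label{eq:odd}
\end{align}
The supremum in~\eqref{eq:odd} is over the $j$-configurations of size $b$ that are \emph{valid at stage $\nu$}, meaning that each of their nodes satisfies $f_v(y)^2\le\f_{k_v}^{(\nu)}(y;1)$ for all $y\in c_{00}$. We call the expression in braces the \emph{value} of the configuration at $x$. These functions are nondecreasing in $\nu$ and $b$, and are bounded by $\|x\|_2^2$ (see~\eqref{eq:l2} below). Their limits $\f_k$ and $\f$ satisfy~\eqref{eq:outer}--\eqref{eq:odd} without superscripts, the configurations being those that are valid at some stage. The space $X$ is the completion of $c_{00}$ under the norm
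$$
\|x\|=\f(x;1)^{1/2}.
$$

\section{Proof of Theorem~\ref{thm:euclid}}\label{sec:euclid}

If a segment $s$ is partitioned into segments $s_1,\ldots,s_r$, then $g_s=\sum_i\alpha_ig_{s_i}$ with $\sum_i\alpha_i^2=1$. Hence
\begin{equation}\label{eq:CS}
g_s(x)^2\le\sum_{i=1}^r g_{s_i}(x)^2.
\end{equation}
Since $g_{\{v\}}=f_v$, the value in~\eqref{eq:odd} is at most
\begin{equation}\label{eq:atoms}
\sum_{\mathrm{atoms}\ a}\f^{(\nu)}_{k_a}(I_ax;b).
\end{equation}
The levels in this sum are distinct and $\sum_k\theta_k\le1/2$, so by induction
\begin{equation}\label{eq:l2}
\f_k^{(\nu)}(x;b)\le\theta_k\|x\|_2^2\qquad\mathrm{and}\qquad\f^{(\nu)}(x;b)\le\|x\|_2^2.
\end{equation}

Call $p(x;b)$ a \emph{gauge} if it is nondecreasing in $b$, is the square of a seminorm in $x$, and satisfies
\begin{equation}\label{eq:gauge}
\max\{p(y;b),p(z;b)\}\le p(y+z;b)\le p(y;b)+p(z;b)\qquad\mathrm{whenever}\ y<z.
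\end{equation}
For a gauge we have $p(Ix;b)\le p(x;b)$ for all intervals $I$, and $p[T]\le p[T']$ whenever $T\subseteq T'$.

\begin{lem}\label{lem:gauge}
The functions $\f_k^{(\nu)}$ and $\f^{(\nu)}$, and hence their limits, are gauges.
\end{lem}

\begin{proof}
We use induction on $\nu$. Only~\eqref{eq:gauge} for the operation~\eqref{eq:odd} needs an argument. Suppose that $y$ is supported in $[1,c]$ and $z$ in $(c,\infty)$. Write $u(x)$ for the contribution of a unit $u$ to the value at $x$. It suffices to find units $u^-,u^+$, each using only nodes and levels of $u$, such that
\begin{equation}\label{eq:cut}
u(y+z)\le u^-(y)+u^+(z),\qquad u^-(y)\le u^-(y+z),\qquad u^+(z)\le u^+(y+z)
\end{equation}
for all such $y,z$. Indeed, the first inequality gives the upper bound in~\eqref{eq:gauge}. Applied with $z=0$ it gives $u(y)\le u^-(y)$, which is at most $u^-(y+z)$ by the second. The same reasoning applies to $z$, and the lower bound follows.

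If $u$ has no segment, or if all the intervals of its segment $s$ lie on the same side of the cut, take $u^\pm=u$. Otherwise the left slot of $u$ lies in $[1,c]$ and the right slot in $(c,\infty)$. Split $s$ into the nodes $s^-$ with $I_v\subseteq[1,c]$, the nodes $s^+$ with $I_v\subseteq(c,\infty)$, and at most one further node $w$. Let $u^-$ consist of the left slot, $s^-$ and the slot $(k_w,I_w)$. Let $u^+$ consist of $(k_w,I_w)$, $s^+$ and the right slot. Then~\eqref{eq:cut} follows from~\eqref{eq:CS}, the inductive hypothesis, and
$$
f_w(y+z)^2\le\f^{(\nu)}_{k_w}(I_w(y+z);b)\le\f^{(\nu)}_{k_w}(I_wy;b)+\f^{(\nu)}_{k_w}(I_wz;b).\qedhere
$$
\end{proof}

In particular $\{e_t\}$ is a bimonotone basis of $X$. By~\eqref{eq:even},
\begin{equation}\label{eq:lower}
\f[T](x)\le\theta_k^{-1}\f_k(x;1)\le\theta_k^{-1}\|x\|^2\qquad(k\ge2\ \mathrm{even},\ T\in\Sch_{n_k}).
\end{equation}

The next lemma is the $N$-point statement announced in the introduction. By a \emph{form} we mean a nonnegative quadratic form, that is, the squared norm of a linear map into Hilbert space.

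\begin{lem}\label{lem:merge}
Fix $N\in\N$ and put $h=\lceil2\log_2N\rceil+4$ and $M=2^h$. For every $b\in\N$ and $x_1,\ldots,x_N\in c_{00}$ there is a form $Q$ on $c_{00}$ such that $Q\le\f(\cdot\,;Mb)$ and $Q(x_i)\ge\theta_0\f(x_i;b)$ for all $i$.
\end{lem}

\begin{proof}
Note that $M\ge9N$ and $M\ge(h+1)N$. We prove by induction on $\nu$ that for all $k$, $b$ and $x_1,\ldots,x_N$ there is a form $Q_k$ with
\begin{equation}\label{eq:induct}
Q_k\le\f_k(\cdot\,;Mb)\qquad\mathrm{and}\qquad Q_k(x_i)\ge\theta_0\f_k^{(\nu)}(x_i;b)\quad\mathrm{for\ all}\ i.
\end{equation}
The forms dominated by $\|\cdot\|_2^2$ are compact under pointwise convergence. We may therefore replace each supremum in the lower bound by one arbitrary choice for each $x_i$, and we may let $\nu\to\infty$ at the end.

If~\eqref{eq:induct} holds at stage $\nu$ for all $k$, then it holds with $\f,\f^{(\nu)}$ in place of $\f_k,\f_k^{(\nu)}$: given sets of levels $F_1,\ldots,F_N$ of size at most $b$, sum the $Q_k$ over $k\in\bigcup_iF_i$. So~\eqref{eq:induct} implies the lemma. For $k=0$, given sets $A_1,\ldots,A_N$ of size at most $b$, take $Q_0(x)=\theta_0\sum_{t\in\bigcup_i A_i}x_t^2$. For $k\ge1$ and $\nu=0$ take $Q_k=0$. We now pass from $\nu$ to $\nu+1$.

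Let $k\ge2$ be even, let $T_1,\ldots,T_N\in\Sch_{n_k}^b$, and put $T=\bigcup_iT_i$. Split each $T$-interval $J_\tau$ into the pieces
$$
J_{\tau,a}=J_\tau\cap[2^a\tau,2^{a+1}\tau)\quad(0\le a<h)\qquad\mathrm{and}\qquad J_{\tau,h}=J_\tau\cap[M\tau,\infty).
$$
The set $T'$ of left endpoints of the nonempty pieces is contained in $\bigcup_{a=0}^h2^aT$, so it belongs to $\Sch_{n_k}^{Mb}$. By the inductive hypothesis there is a form $Q^\tau\le\f(\cdot\,;M\tau)$ with $Q^\tau(J_{\tau,h}x_i)\ge\theta_0\f^{(\nu)}(J_{\tau,h}x_i;\tau)$ for all $i$. Define
$$
Q_k(x)=\theta_k\sum_{\tau\in T}\Big(\theta_0\sum_{a<h}\|J_{\tau,a}x\|_2^2+Q^\tau(J_{\tau,h}x)\Big).
$$
For $a<h$ we have $|J_{\tau,a}|\le2^a\tau$, so $\theta_0\|J_{\tau,a}x\|_2^2=\f_0(J_{\tau,a}x;2^a\tau)$. Hence $Q_k\le\theta_k\f[T']\le\f_k(\cdot\,;Mb)$. On the other hand, \eqref{eq:l2} and~\eqref{eq:gauge} give
$$
Q_k(x_i)\ge\theta_0\theta_k\sum_{\tau\in T}\sum_{a\le h}\f^{(\nu)}(J_{\tau,a}x_i;\tau)\ge\theta_0\theta_k\f^{(\nu)}[T](x_i)\ge\theta_0\theta_k\f^{(\nu)}[T_i](x_i),
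$$
as required.

Let $j$ be odd, and choose for each $x_i$ a $j$-configuration of size $b$ that is valid at stage $\nu$. Together these have at most $Nb$ segments and $2Nb$ slots. Consider the finite tree formed by the nodes of the segments and their ancestors. It has at most $Nb$ leaves. Therefore at most $Nb$ of its vertices have more than one child, and these branching vertices have at most $2Nb$ children altogether. Let $F$ consist of the levels of these children and the levels of the slots, so that $|F|\le3Nb$. Call a node of the finite tree \emph{exceptional} if its level is in $F$. Since nodes of equal level are siblings, there are at most $4Nb$ exceptional nodes. Every other node is an only child, and is the only node of its level in the finite tree.

Let $U$ be the set of nonexceptional nodes that lie on at least one of the segments. Call $v\in U$ \emph{initial} if it is the first node of a segment, or its parent is the last node of a segment, or its parent is exceptional. There are at most $6Nb$ initial nodes. If $v\in U$ is not initial, then its parent belongs to $U$ and lies on exactly the same segments as $v$. Thus $U$ is partitioned into at most $6Nb$ segments $P$, each of which is contained in or disjoint from each of the original segments. The segments $P$ and the slots $(k,\N)$ with $k\in F$, each regarded as a unit, form a valid $j$-configuration of size $9Nb\le Mb$. With the forms $Q_k$ supplied by~\eqref{eq:induct} at stage $\nu$, it follows that
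$$
Q_j(x)=\theta_j\Big(\sum_Pg_P(x)^2+\sum_{k\in F}Q_k(x)\Big)\le\f_j(x;Mb).
$$
Each segment of the $i$th configuration is a disjoint union of some of the $P$ and of exceptional nodes. No level occurs twice in that configuration. By~\eqref{eq:CS} and validity, its value at $x_i$ is therefore at most
$$
\sum_Pg_P(x_i)^2+\sum_{k\in F}\f_k^{(\nu)}(x_i;b)\le\frac{Q_j(x_i)}{\theta_0\theta_j}.
$$
This proves~\eqref{eq:induct} at stage $\nu+1$.
\end{proof}

We can now prove Theorem~\ref{thm:euclid}. Put $N=n(n+1)/2+1\le2n^2$, so that $h\le m$ in Lemma~\ref{lem:merge}. Let $W=[m,m2^m)$ and $R=[m2^m,\infty)$. Applying~\eqref{eq:lower} with $k=2$ to the sets $\{2^am:0\le a<m\}$ and $\{m2^m\}$, both of which are in $\Sch_1$, we get
$$
\theta_0\|Wx\|_2^2\le256\|x\|^2\qquad\mathrm{and}\qquad\f(Rx;M)\le256\|x\|^2.
$$
Let $x_1,\ldots,x_N\in c_{00}$ be supported in $[m,\infty)$. Apply Lemma~\ref{lem:merge} to $Rx_1,\ldots,Rx_N$ with $b=1$ to obtain a form $Q'$, and put $Q(x)=\theta_0\|Wx\|_2^2+Q'(Rx)$. By the last display, \eqref{eq:l2} and~\eqref{eq:gauge},
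\begin{equation}\label{eq:Npoints}
Q\le512\|\cdot\|^2\qquad\mathrm{and}\qquad Q(x_i)\ge\tfrac14\left(\|Wx_i\|^2+\|Rx_i\|^2\right)\ge\tfrac14\|x_i\|^2\quad\mathrm{for\ all}\ i.
\end{equation}
The set $\mathcal K$ of forms on $X$ dominated by $512\|\cdot\|^2$ is convex, pointwise compact, and equicontinuous on bounded sets. By approximation, any $N$ points of $G$ admit some $Q\in\mathcal K$ with $Q(x_i)\ge\frac14\|x_i\|^2$ for all $i$. In other words, any $N$ of the compact convex sets
$$
\left\{Q|_G:\ Q\in\mathcal K,\ Q(x)\ge\tfrac14\|x\|^2\right\},\qquad x\in G,
$$
have a common point. They lie in the space of quadratic forms on $G$, which has dimension $N-1$. By Helly's theorem~\cite{DGK63} they all have a common point. So there is $Q\in\mathcal K$ with $Q\ge\frac14\|\cdot\|^2$ on $G$. Hence $c_2(G)\le\sqrt{2048}<46$, and the $Q$-orthogonal projection $\Pi$ of $X$ onto $G$ satisfies $\frac14\|\Pi x\|^2\le Q(\Pi x)\le Q(x)\le512\|x\|^2$.

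For an arbitrary $n$-dimensional subspace $E$, let $G$ be its intersection with the closed span of $\{e_t\}_{t\ge m}$, where $m=\lceil4\log_2n\rceil+7$. This is a $46$-Euclidean, $46$-complemented subspace of codimension less than $m$ in $E$. That gives~\eqref{eq:weak} for large $n$, and for bounded $n$ a one-dimensional subspace will do. The J-L lemma follows as in~\cite[Section 3]{JN10}. Given $x_1,\ldots,x_n$, let $E$ be their span, with $G$ and $\Pi$ as above. The Euclidean J-L lemma gives a linear map $L_0:G\to G$ of rank $O(\log n)$ that preserves the distances between the points $\Pi x_i$ up to a constant factor. The map $x\mapsto(x-\Pi x)+L_0\Pi x$ has rank $O(\log n)$ on $E$ and does the same for the points $x_i$. Compose it with any projection of $X$ onto $E$.\qed

\section{Proof of Theorem~\ref{thm:HI}}\label{sec:HI}

In this section all vectors are in $c_{00}$ and are supported in $[3,\infty)$. For a gauge $p$ put
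$$
p\ord n(x)=\sup_{T\in\Sch_n}p[T](x).
$$
If $x$ is supported in $[b,\infty)$, then $p(x;b)\le p\ord0(x)$, and replacing each $\tau\in T$ by $\max\{\tau,b\}$ does not decrease $p[T](x)$. In particular we may always take $T\subseteq[3,\infty)$. For a set $L$ of levels, let $\f_L$ be the gauge defined like $\f$ in~\eqref{eq:outer}, but with $F\subseteq L$. We write $\f_{>j}$ when $L=(j,\infty)$.

\begin{lem}\label{lem:expand}
Fix a $j$-configuration of size $b\ge3$. There is $T\in\Sch_{n_j+2}$, $T\subseteq[b,\infty)$, such that if $\A$ is a set of its atoms with levels in $L$ and $y$ is supported in $[b,\infty)$, then
\begin{equation}\label{eq:flatten}
\sum_{a\in\A}\f_{k_a}(I_ay;b)\le\f_L[T](y).
\end{equation}
Moreover, for all $k\ge1$, $n\ge0$ and $x$,
\begin{equation}\label{eq:expand}
\f_k\ord n(x)\le\theta_k\,\f\ord{n+n_k+2}(x).
\end{equation}
\end{lem}

\begin{proof}
Let $T$ be the set of the numbers $\max\{\min I_a,b\}$, where $a$ runs over all atoms. Each unit contributes a member of $\Sch_{n_j}^3$. So $T$ is a union of three members of $\Sch_{n_j+1}$, and $T\in\Sch_{n_j+2}$. If $I_a$ meets a $T$-interval $J$, then it contains $\min J$. Hence at most one atom of each unit meets $J$, and these atoms have distinct levels. By~\eqref{eq:gauge}, the left side of~\eqref{eq:flatten} is at most $\sum_J\f_L(Jy;b)\le\f_L[T](y)$.

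For~\eqref{eq:expand}, let $T\in\Sch_n$ and $\tau\in T$. Then
$$
\f_k(J_\tau x;\tau)\le\theta_k\sup\left\{\f[T_\tau](J_\tau x):\ T_\tau\in\Sch_{n_k+2},\ T_\tau\subseteq J_\tau\right\}.
$$
For odd $k$ this follows from~\eqref{eq:atoms} and~\eqref{eq:flatten}. For even $k$ it follows from~\eqref{eq:even}, since a member of $\Sch_{n_k}^\tau$ contained in $[\tau,\infty)$ is in $\Sch_{n_k+1}$. Finally, $\sum_\tau\f[T_\tau](J_\tau x)\le\f[\bigcup_\tau T_\tau](x)$, and $\bigcup_\tau T_\tau\in\Sch_{n+n_k+2}$ by~\eqref{eq:compose}.
\end{proof}

Let $\mu$ be the repeated average of order $r\ge1$ along $t_1<t_2<\cdots$, and write $\mu(B)=\sum_{l\in B}\mu_l$. We recall the standard estimate
\begin{equation}\label{eq:small}
\{t_l:l\in B\}\in\Sch_{r-1}\quad\Longrightarrow\quad\mu(B)\le\frac{2^r-1}{t_1}.
\end{equation}
It is clear for $r=1$. For order $r+1$, the constituent averages of order $r$ start at points $s_1<s_2<\cdots$ with $s_{i+1}\ge2s_i$. If the $i$th is the first one that meets $B$, then $\{t_l:l\in B\}$ is a union of at most $s_{i+1}$ members of $\Sch_{r-1}$. The constituents therefore give $B$ a total mass of at most $1+\sum_{i'>i}s_{i+1}(2^r-1)/s_{i'}\le2^{r+1}-1$. Dividing by $t_1$ completes the induction.

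Given an infinite block sequence $\{x_l\}$ with $t_l=\min\supp x_l$, and signs $\e_l$, we call
$$
x=\sum_{l=1}^d\e_l\sqrt{\mu_l}\,x_l
$$
an \emph{average of order $r$}. We write $\delta=2^r/t_1$, and $x_\Lambda=\sum_{l\in\Lambda}\e_l\sqrt{\mu_l}\,x_l$ for an interval $\Lambda\subseteq\{1,\ldots,d\}$. Let $T\in\Sch_n$ with $n<r$. Say that $l\le d$ is \emph{hit} if $T$ meets $[t_l,t_{l+1})$. The points $t_l$ with $l$ hit, apart from the first one, are obtained by moving points of $T$ to the right. So the hit indices have measure at most $2\delta$ by~\eqref{eq:small}. For $\tau\in T$, the indices $l$ that are not hit and have $t_l\in J_\tau$ form an interval $\Lambda_\tau$, and $t_l>\tau$ for all of them. By~\eqref{eq:gauge}, every gauge $p\le\f$ satisfies
\begin{equation}\label{eq:split}
p[T](x)\le2\delta\max_{l\le d}\f\ord n(x_l)+\sum_{\tau\in T}p(x_{\Lambda_\tau};\tau).
\end{equation}

By a block subspace we mean the linear span of an infinite block sequence. The tails of a block subspace are again block subspaces, so the vectors produced in Lemmas~\ref{lem:flat} and~\ref{lem:exact} can be taken to start as far to the right as we wish.

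\begin{lem}\label{lem:flat}
For every block subspace $Y$ and every $n$ there is $y\in Y$ with $\|y\|=1$ and $\f\ord n(y)\le1024$.
\end{lem}

\begin{proof}
Suppose not, and fix an even $k\ge2$ with $n_k\ge2^{k+1}(n+1)$. Let $x$ be an average of order $n+1$ of a normalized block sequence in $Y$. By~\eqref{eq:split} and~\eqref{eq:lower}, $\f\ord n(x)\le2\delta\theta_k^{-1}+256$, which is at most $512$ if $t_1$ is large. In that case our assumption gives $\|x\|^2<1/2$.

Start with a normalized block sequence $\{y_l\}$ in $Y$, form an infinite block sequence of such averages, normalize it, and repeat. After $q=2^{k+1}$ rounds we have a unit vector $y=\sum_{l\in A}a_ly_l$ with $\sum_{l\in A} a_l^2>2^q=\theta_k^{-1}$. By~\eqref{eq:compose}, the set $T=\{\min\supp y_l:l\in A\}$ is in $\Sch_{q(n+1)}\subseteq\Sch_{n_k}$. Since $\f[T](y)\ge\sum_{l\in A} a_l^2$, this contradicts~\eqref{eq:lower}.
\end{proof}

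The following upper estimate will be used twice, once at an even level and once at an odd level. Given an average $x$ and a constant $C$, say that a gauge $p$ has \emph{density $\eta$} if for every nonempty interval $\Lambda\subseteq\{1,\ldots,d\}$ and every $3\le b<t_{\min\Lambda}$,
$$
p(x_\Lambda;b)\le\eta\mu(\Lambda)+2C\max\{\mu(B):\ B\subseteq\Lambda,\ |B|\le4b\}.
$$

\begin{lem}\label{lem:basic}
Let $j\ge1$ and let $x$ be an average of order $n_j$ of $\{x_l\}$, with $\delta\le\theta_j^2/30$. Assume that $\f_j$ has density $\eta$, and that there are pairwise disjoint sets of levels $R_l$ such that for all $l$,
\begin{equation}\label{eq:hyp}
\f\ord{n_j+2}(x_l)\le C\qquad\mathrm{and}\qquad\f_{(j,\infty)\setminus R_l}\ord0(x_l)\le3C\theta_j^2.
\end{equation}
Then
$$
\f\ord{4n_{j-1}}(x)\le2\eta+10C\theta_j^2\qquad\mathrm{and}\qquad\f_{>j}\ord{4n_{j-1}}(x)\le4C\theta_j^2.
$$
\end{lem}

\begin{proof}
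If a gauge $p\le\f$ has density $\eta'$, then
\begin{equation}\label{eq:transfer}
p\ord n(x)\le\eta'+10C\delta\qquad(n\le n_j-2).
\end{equation}
To see this, apply~\eqref{eq:split}, and let $B_\tau\subseteq\Lambda_\tau$ attain the maximum in the definition of density for $b=\tau$. The set $\{t_l:l\in B_\tau\}$ lies in $[\tau,\infty)$ and is in $\Sch_1^4$. By~\eqref{eq:compose} the union of these sets is in $\Sch_{n+1}^4$, so $\sum_\tau\mu(B_\tau)\le4\delta$ by~\eqref{eq:small}. This gives~\eqref{eq:transfer}.

We read off three densities from~\eqref{eq:gauge} and~\eqref{eq:hyp}. The gauge $\f$ has density $C$. The gauge $\f_0$ has density $0$, since a set of $b$ coordinates meets the supports of at most $b$ of the $x_l$. The gauge $\f_{>j}$ has density $3C\theta_j^2$, since a set of $b$ levels meets at most $b$ of the $R_l$. The last of these and~\eqref{eq:transfer} give the second assertion.

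Write $a_n=\f\ord n(x)$. We have $\f\le\f_0+\sum_{1\le k<j}\f_k+\f_j+\f_{>j}$. Use~\eqref{eq:expand} for the levels $1\le k<j$ and~\eqref{eq:transfer} for the other three terms. For $n\le n_j-2$ this yields
$$
a_n\le\tfrac12a_{n+n_{j-1}+2}+\eta+4C\theta_j^2,
$$
while $a_n\le2C$ by~\eqref{eq:transfer}. Iterate $2^{j+2}$ times, starting from $n=4n_{j-1}$. This is allowed because $4n_{j-1}+2^{j+2}(n_{j-1}+2)\le2^{j+4}n_{j-1}-2=n_j-2$. Since $2^{-2^{j+2}}=\theta_j^2$, the first assertion follows.
\end{proof}

\begin{lem}\label{lem:exact}
For every block subspace $Y$ and every even $k\ge2$ there are $z\in Y$, a rational vector $f$ and $\nu\in\N$ such that $\supp f=[\min\supp z,\max\supp z]$, $f(z)=1$, $f^2\le\f_k^{(\nu)}(\cdot\,;1)$, and
\begin{equation}\label{eq:exact}
\f\ord{4n_{k-1}}(z)\le2^{13},\qquad\f_{>k}\ord{4n_{k-1}}(z)\le2^{13}\theta_k.
\end{equation}
\end{lem}

\begin{proof}
Put $C=1024$. Using Lemma~\ref{lem:flat}, choose alternately integers $k=K_1<K_2<\cdots$ and unit vectors $x_1<x_2<\cdots$ in $Y$, with $x_1$ far to the right, such that
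$$
\f\ord{n_{K_l}+2}(x_l)\le C\qquad\mathrm{and}\qquad\sum_{i>K_{l+1}}\theta_i\|x_l\|_2^2\le\theta_k^2.
$$
By~\eqref{eq:expand}, $\f_i\ord0(x_l)\le C\theta_i$ for $1\le i\le K_l$. Together with~\eqref{eq:l2}, this gives~\eqref{eq:hyp} for $j=k$ and $R_l=(K_l,K_{l+1}]$. It also shows that $\f_k$ has density $C\theta_k$ for the average $x$ of order $n_k$. Put $z=(2/\theta_k)^{1/2}x$. Lemma~\ref{lem:basic} gives~\eqref{eq:exact}, and taking $T=\{t_1,\ldots,t_d\}$ in~\eqref{eq:even} gives $\f_k(z;1)\ge2$.

Choose $\nu\ge1$ with $\f_k^{(\nu)}(z;1)>1$, and let $I=[\min\supp z,\max\supp z]$. The function $\f_k^{(\nu)}(\cdot\,;1)\ge\theta_k\f_0(\cdot\,;1)$ is the square of a norm which does not increase under restriction to $I$. By the Hahn-Banach theorem there is $f$ supported in $I$ with $f^2\le\f_k^{(\nu)}(\cdot\,;1)$ and $f(z)>1$. After shrinking and perturbing $f$ slightly, we may assume that its coordinates in $I$ are nonzero rationals. Now replace $z$ by $z/f(z)$.
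\end{proof}

We are ready to prove Theorem~\ref{thm:HI}. By the usual perturbation argument it is enough to consider two block subspaces $Y$ and $Z$. Fix an odd $j$ and put $C=2^{13}$. Choose inductively pairs $(z_l,f_l)$ as in Lemma~\ref{lem:exact}, at the levels
$$
k_l=\sigma(j;f_1,\ldots,f_{l-1}),
$$
with $z_1<z_2<\cdots$, with $z_l\in Y$ for even $l$ and $z_l\in Z$ for odd $l$, and with $2^{n_j}/\min\supp z_1\le\theta_j^2/30$. Let $(\mu_1,\ldots,\mu_d)$ be the repeated average of order $n_j$ along $t_l=\min\supp z_l=\min\supp f_l$. Define
$$
y=\sum_{l\le d,\ l\ \mathrm{even}}\sqrt{\mu_l}\,z_l\in Y,\qquad z=\sum_{l\le d,\ l\ \mathrm{odd}}\sqrt{\mu_l}\,z_l\in Z.
$$
The nodes $v_l=(f_1,\ldots,f_l)$, $1\le l\le d$, form a segment $s_0$ that is valid at some stage. They have weights $\mu_l$ and levels $k_l$, and $g_{s_0}(y+z)=\sum_l\mu_l=1$. Therefore
\begin{equation}\label{eq:plus}
\|y+z\|^2\ge\theta_j.
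\end{equation}

We shall apply Lemma~\ref{lem:basic} to the average $x=y-z=\sum_{l\le d}(-1)^l\sqrt{\mu_l}\,z_l$, with $R_l=\{k_l\}$. The levels $k_l$ are distinct and larger than $j$. Put $L_l=(j,\infty)\setminus\{k_l\}$. For $j<k<k_l$ we have $n_j+n_k+4\le4n_{k_l-1}$, and also $n_j+2\le4n_{k_l-1}$. So~\eqref{eq:exact} and~\eqref{eq:expand} give
\begin{equation}\label{eq:off}
\f\ord{n_j+2}(z_l)\le C\qquad\mathrm{and}\qquad\f_{L_l}\ord{n_j+2}(z_l)\le C\sum_{j<k<k_l}\theta_k+C\theta_{k_l}\le3C\theta_j^2.
\end{equation}
In particular~\eqref{eq:hyp} holds.

We claim that $\f_j$ has density $C\theta_j^2$. Fix an interval $\Lambda$, an integer $3\le b<t_{\min\Lambda}$, and a valid $j$-configuration of size $b$. For each of its segments $s$, the set $s'=s\cap s_0$ is either empty or a segment. Suppose that $s'$ contains some $v_l$ with $l\in\Lambda$, and let $l(s)$ be the least such $l$. Since the weights are nonincreasing and the signs alternate,
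$$
g_{s'}(x_\Lambda)^2=\frac{\big(\sum_{l\in\Lambda:\ v_l\in s'}(-1)^l\mu_l\big)^2}{\sum_{v_l\in s'}\mu_l}\le\mu_{l(s)}.
$$
If there is no such $l$, then $s'$ contributes nothing. Different segments give different indices $l(s)$, because they have no level in common.

Let $\A$ be the set of atoms of the configuration that are not nodes of $s_0$. A node of level $k_l$ has parent $(f_1,\ldots,f_{l-1})$, and a branch leaves $s_0$ at most once. Hence each unit has at most three atoms in $\A$ with levels among $k_1,\ldots,k_d$: its two slots and one node. Let $B$ be the set of those $l\in\Lambda$ such that $l=l(s)$ for some $s$, or $k_l$ is the level of an atom in $\A$. Then $|B|\le4b$. By~\eqref{eq:CS}, validity and~\eqref{eq:gauge}, the value of the configuration at $x_\Lambda$ is at most
$$
\mu(B)+\sum_{l\in\Lambda}\mu_l\sum_{a\in\A}\f_{k_a}(I_az_l;b).
$$
By~\eqref{eq:flatten} and~\eqref{eq:off}, the inner sum is at most $C$ for every $l$. It is at most $3C\theta_j^2$ for $l\notin B$, since in that case all the atoms of $\A$ have levels in $L_l$. The value is thus at most $3C\theta_j^2\mu(\Lambda)+2C\mu(B)$. Multiplying by $\theta_j\le1/16$ proves the claim.

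Lemma~\ref{lem:basic} now gives $\|y-z\|^2\le12C\theta_j^2$. Comparing with~\eqref{eq:plus}, we obtain
$$
\|y-z\|^2\le12C\theta_j\,\|y+z\|^2.
$$
Since $j$ can be arbitrarily large, $X$ is HI. The closed spans of the even terms and of the odd terms of an unconditional basic sequence would violate the HI condition, so $X$ contains no such sequence.\qed

\section{Remarks and open problems}

We close with some consequences of the construction and some questions that it leaves open.

\begin{enumerate}
\item The vectors $y,z$ at the end of Section~\ref{sec:HI} are disjointly supported and almost parallel, and they can be found arbitrarily far out. So the Euclidean structures of Theorem~\ref{thm:euclid} are far from diagonal with respect to the basis. In Lemma~\ref{lem:merge} the nondiagonal part consists of the rank one forms $g_P^2$. The coding serves two purposes: it destroys unconditionality, as usual, and it also ensures that $N$ segments can be cut into $O(N)$ pieces that interact at only $O(N)$ levels.

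\item One could replace Helly's theorem in Section~\ref{sec:euclid} by testing on a net of the unit sphere of $G$. This would require exponentially many points, and a correspondingly longer window $W$.

\item An HI space is not isomorphic to any of its proper subspaces~\cite{GM93}, and every infinite dimensional subspace of $X$ is HI. Thus the property obtained in~\cite{ABR10} for block subspaces holds for all closed subspaces of $X$.

\item Every infinite dimensional subspace of an order continuous Banach lattice contains an unconditional basic sequence~\cite[Section 1.c]{LT79}. Hence no infinite dimensional subspace of $X$ embeds into such a lattice. In particular, weak Hilbert spaces cannot be reduced to the lattice case of~\cite{NT92}, even after passing to a subspace.

\item Being a weak Hilbert space, $X$ has type $2-\e$ and cotype $2+\e$ for all $\e>0$. Does it have type $2$? Is there an HI weak Hilbert space of cotype $2$? We also do not know whether $X^*$ is HI.

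\item Is there an infinite dimensional weak Hilbert space on which every operator is a compact perturbation of a multiple of the identity? Our construction gives no control of the strictly singular operators on $X$.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{AA92}
D.~E. Alspach and S.~A. Argyros.
\newblock Complexity of weakly null sequences.
\newblock {\em Dissertationes Math.}, 321, 1992.

\bibitem{AAT06}
S.~A. Argyros, A.~D. Arvanitakis, and A.~G. Tolias.
\newblock Saturated extensions, the attractors method and hereditarily James tree spaces.
\newblock In {\em Methods in Banach space theory}, pages 1--90. Cambridge Univ. Press, 2006.

\bibitem{ABR10}
S.~A. Argyros, K.~Beanland, and T.~Raikoftsalis.
\newblock A weak Hilbert space with few symmetries.
\newblock {\em C. R. Math. Acad. Sci. Paris}, 348:1293--1296, 2010. Full version: arXiv:0910.4401.

\bibitem{AD97}
S.~A. Argyros and I.~Deliyanni.
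\newblock Examples of asymptotic $\ell_1$ Banach spaces.
\newblock {\em Trans. Amer. Math. Soc.}, 349:973--995, 1997.

\bibitem{ADKM98}
S.~A. Argyros, I.~Deliyanni, D.~N. Kutzarova, and A.~Manoussakis.
\newblock Modified mixed Tsirelson spaces.
\newblock {\em J. Funct. Anal.}, 159:43--109, 1998.

\bibitem{AMT98}
S.~A. Argyros, S.~Mercourakis, and A.~Tsarpalias.
\newblock Convex unconditionality and summability of weakly null sequences.
\newblock {\em Israel J. Math.}, 107:157--193, 1998.

\bibitem{CJT84}
P.~G. Casazza, W.~B. Johnson, and L.~Tzafriri.
\newblock On Tsirelson's space.
\newblock {\em Israel J. Math.}, 47:81--98, 1984.

\bibitem{DGK63}
L.~Danzer, B.~Gr\"unbaum, and V.~Klee.
\newblock Helly's theorem and its relatives.
\newblock In {\em Proc. Sympos. Pure Math., Vol. VII}, pages 101--180. Amer. Math. Soc., 1963.

\bibitem{DM07}
I.~Deliyanni and A.~Manoussakis.
\newblock Asymptotic $\ell_p$ hereditarily indecomposable Banach spaces.
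\newblock {\em Illinois J. Math.}, 51:767--803, 2007.

\bibitem{Ed91}
A.~Edgington.
\newblock Some more weak Hilbert spaces.
\newblock {\em Studia Math.}, 100:1--11, 1991.

\bibitem{Fer97}
V.~Ferenczi.
\newblock A uniformly convex hereditarily indecomposable Banach space.
\newblock {\em Israel J. Math.}, 102:199--225, 1997.

\bibitem{FJ74}
T.~Figiel and W.~B. Johnson.
\newblock A uniformly convex Banach space which contains no $\ell_p$.
\newblock {\em Compositio Math.}, 29:179--190, 1974.

\bibitem{FLM77}
T.~Figiel, J.~Lindenstrauss, and V.~D. Milman.
\newblock The dimension of almost spherical sections of convex bodies.
\newblock {\em Acta Math.}, 139:53--94, 1977.

\bibitem{Gow94}
W.~T. Gowers.
\newblock A Banach space not containing $c_0$, $\ell_1$ or a reflexive subspace.
\newblock {\em Trans. Amer. Math. Soc.}, 344:407--420, 1994.

\bibitem{Gow96}
W.~T. Gowers.
\newblock A new dichotomy for Banach spaces.
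\newblock {\em Geom. Funct. Anal.}, 6:1083--1093, 1996.

\bibitem{GM93}
W.~T. Gowers and B.~Maurey.
\newblock The unconditional basic sequence problem.
\newblock {\em J. Amer. Math. Soc.}, 6:851--874, 1993.

\bibitem{J80}
W.~B. Johnson.
\newblock Banach spaces all of whose subspaces have the approximation property.
\newblock In {\em Special topics of applied mathematics}, pages 15--26. North-Holland, 1980.

\bibitem{JL84}
W.~B. Johnson and J.~Lindenstrauss.
\newblock Extensions of Lipschitz mappings into a Hilbert space.
\newblock {\em Contemp. Math.}, 26:189--206, 1984.

\bibitem{JN10}
W.~B. Johnson and A.~Naor.
\newblock The Johnson-Lindenstrauss lemma almost characterizes Hilbert space, but not quite.
\newblock {\em Discrete Comput. Geom.}, 43:542--553, 2010. arXiv:0807.1919.

\bibitem{JP91}
W.~B. Johnson and G.~Pisier.
\newblock The proportional UAP characterizes weak Hilbert spaces.
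\newblock {\em J. London Math. Soc. (2)}, 44:525--536, 1991.

\bibitem{Kom94}
R.~Komorowski.
\newblock On constructing Banach spaces with no unconditional basis.
\newblock {\em Proc. Amer. Math. Soc.}, 120:101--107, 1994.

\bibitem{KT95}
R.~Komorowski and N.~Tomczak-Jaegermann.
\newblock Banach spaces without local unconditional structure.
\newblock {\em Israel J. Math.}, 89:205--226, 1995.

\bibitem{LT79}
J.~Lindenstrauss and L.~Tzafriri.
\newblock {\em Classical Banach spaces II}.
\newblock Springer-Verlag, 1979.

\bibitem{MR77}
B.~Maurey and H.~P. Rosenthal.
\newblock Normalized weakly null sequence with no unconditional subsequence.
\newblock {\em Studia Math.}, 61:77--98, 1977.

\bibitem{NT92}
N.~J. Nielsen and N.~Tomczak-Jaegermann.
\newblock Banach lattices with property (H) and weak Hilbert spaces.
\newblock {\em Illinois J. Math.}, 36:345--371, 1992.

\bibitem{OS95}
E.~Odell and Th.~Schlumprecht.
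\newblock On the richness of the set of $p$'s in Krivine's theorem.
\newblock In {\em Geometric aspects of functional analysis}, pages 177--198. Birkh\"auser, 1995.

\bibitem{P88}
G.~Pisier.
\newblock Weak Hilbert spaces.
\newblock {\em Proc. London Math. Soc. (3)}, 56:547--579, 1988.

\bibitem{P89}
G.~Pisier.
\newblock {\em The volume of convex bodies and Banach space geometry}.
\newblock Cambridge Univ. Press, 1989.

\bibitem{Sch91}
Th.~Schlumprecht.
\newblock An arbitrarily distortable Banach space.
\newblock {\em Israel J. Math.}, 76:81--95, 1991.

\bibitem{Sua19}
J.~Su\'arez de la Fuente.
\newblock A space with no unconditional basis that satisfies the Johnson-Lindenstrauss lemma.
\newblock {\em Results Math.}, 74, 2019.

\end{thebibliography}

\end{document}
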